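\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\newenvironment{Named}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{{\mathbb F_p}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\0}{{\bar 0}}
\newcommand{\1}{{\bar 1}}
\newcommand{\tS}{\tilde{\mathfrak S}}
\newcommand{\tA}{\tilde{\mathfrak A}}
\newcommand{\Blo}{\mathcal B}
\newcommand{\blo}{\mathfrak b}
\newcommand{\cT}{\mathcal T}
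\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathscr W}
\newcommand{\bW}{\overline{\mathscr W}}
\newcommand{\cJ}{\mathscr J}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\spl}{\sim_{\rm spl}}
\newcommand{\sspl}{\sim_{\rm sspl}}
\newcommand{\sop}{{\rm sop}}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\BW}{BW}

\begin{document}

\title[Brou\'e's conjecture over $\Z_p$ for double covers]{Splendid equivalences and Brou\'e's conjecture over $\Z_p$ for double covers of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
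We prove that every block with abelian defect group of a double cover of a symmetric or alternating group is splendidly Rickard equivalent to its Brauer correspondent, over $\Z_p$ and over any other complete discrete valuation ring of mixed characteristic. Among spin blocks this was known for the RoCK blocks of Kleshchev and Livesey; for a general spin block only a derived equivalence over an algebraically closed field was available. The main step holds for arbitrary defect groups. It is a splendid version of the Kessar--Schaps equivalences over $\Z_p$, in which a quadratic residue attached to the $\bar p$-core appears alongside its parity. This disproves a conjecture of Du and Huang as stated, and proves a corrected form of it. The method is a uniqueness theorem for invertible complexes of $i$-induction and $i$-restriction bimodules.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following strong form of Brou\'e's conjecture, proposed by Kessar and Linckelmann \cite{KeL}.

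\begin{Named}{Refined abelian defect group conjecture}
Let $\cO$ be any complete discrete valuation ring of characteristic $0$ with residue field $\kk$ of characteristic $p$, and let $G$ be a finite group. Each block of $\cO G$ with abelian defect group is splendidly Rickard equivalent to its Brauer correspondent.
\end{Named}

No splitting hypothesis is made, so $\cO=\Z_p$ is allowed. This is why the conjecture also governs the action of Galois automorphisms on characters.

\subsection{Brou\'e's conjecture for double covers}\label{SSHistory}
Let $\tS_n$ be a double cover of the symmetric group, with central involution $z$, and let $\tA_n\leq \tS_n$ cover the alternating group. We put $\eta=1$ or $\eta=-1$ according as the lifts of transpositions square to $1$ or to $z$, and keep $\eta$ fixed. For $p=2$ the refined conjecture for these groups is \cite[Theorem 1.2]{DH}. For odd $p$, the blocks on which $z$ acts trivially are blocks of symmetric and alternating groups, and these are covered by \cite[Theorem 7.6]{CR} and \cite{Hu}. So let $p$ be odd and consider the \emph{spin blocks}, on which $z$ acts as $-1$.

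To a $\bar p$-core $\rho$ and an integer $d\geq0$ with $|\rho|+dp=n$ corresponds a spin superblock $\Blo_R^{\rho,d}$ of $R\tS_n$, where $R$ is $\cO$ or a field of characteristic $p$. If $d>0$, it is a block of $R\tS_n$ and its even part $(\Blo_R^{\rho,d})_\0$ is a block of $R\tA_n$. We write $\blo_R^{\rho,d}$ and $(\blo_R^{\rho,d})_\0$ for their Brauer correspondents. The defect groups are abelian exactly when $d<p$. Let $\F$ be an algebraic closure of $\Fp$. Kleshchev and Livesey introduced the $d$-Rouquier $\bar p$-cores, whose blocks are called \emph{RoCK}, and proved \cite[Theorems D, E]{KL1}:

\begin{Named}{Theorem (Kleshchev--Livesey)}
If $0<d<p$ and $\rho$ is $d$-Rouquier, then each of $\Blo_\F^{\rho,d}$ and $(\Blo_\F^{\rho,d})_\0$ is Morita equivalent to a twisted wreath product or to its even part, and is derived equivalent to its Brauer correspondent.
\end{Named}

The passage from RoCK blocks to all blocks over $\F$ was made in \cite{BK} and \cite{ELV}, which settle a conjecture of Kessar and Schaps \cite{KS}. For a strict partition $\la$ with $h(\la)$ parts, put $N(\la):=|\la|-h(\la)$.

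\begin{Named}{Theorem (Brundan--Kleshchev, Ebert--Lauda--Vera)}
Let $d>0$. If $N(\rho)+N(\rho')$ is even, then $\Blo_\F^{\rho,d}$ and $\Blo_\F^{\rho',d}$ are derived equivalent, and so are their even parts. If it is odd, then $\Blo_\F^{\rho,d}$ is derived equivalent to $(\Blo_\F^{\rho',d})_\0$.
\end{Named}

Subsequent work has concerned RoCK blocks. Kleshchev \cite{K} describes them over $\F$ for all $d$. For $d<p$, splendid equivalences with the Brauer correspondents were constructed over large enough $\cO$ in \cite{KL2}, where the case of a general spin block over $\cO$ is left open. Du and Huang then removed the assumption on $\cO$ \cite[Theorem 1.10]{DH}. We write $\spl$ for splendid Rickard equivalence.

\begin{Named}{Theorem (Du--Huang)}
If $0<d<p$ and $\rho$ is $d$-Rouquier, then $\Blo_{\Z_p}^{\rho,d}\spl\blo_{\Z_p}^{\rho,d}$ and $(\Blo_{\Z_p}^{\rho,d})_\0\spl(\blo_{\Z_p}^{\rho,d})_\0$.
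\end{Named}

\subsection{Arbitrary spin blocks}
Our main result removes the RoCK hypothesis. It is proved in \S\ref{SSBroue}.

\begin{Named}{Theorem A}
The refined abelian defect group conjecture holds for every block of $\tS_n$ and $\tA_n$, for all $n$, all $p$ and all $\cO$.
\end{Named}

Du and Huang proposed to reach Theorem A through \cite[Conjecture 1.12]{DH}, according to which the first assertion of the Brundan--Kleshchev and Ebert--Lauda--Vera theorem should hold over $\Z_p$, with splendid equivalences. This fails for every odd $p$ and every $d>0$. For instance, when $p=5$ the blocks of $\F_5\tA_7$ and $\F_5\tA_9$ with cores $(2)$ and $(4)$ have two and four simple modules, respectively (Example~\ref{ExCounter}). The missing invariant is the square class of
$$
\De(\la):=(-1)^{N(\la)(N(\la)-1)/2}\,(2\eta)^{N(\la)}\,\la_1\cdots\la_{h(\la)}.
$$
The next two theorems, proved in \S\ref{SSKS}, put no restriction on the defect group.

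\begin{Named}{Theorem B}
Let $\rho,\rho'$ be $\bar p$-cores and $d,d'>0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $d=d'$, $N(\rho)+N(\rho')$ is even, and $\De(\rho)\De(\rho')$ is a square in $\kk$;
\item[(ii)] $\Blo_\cO^{\rho,d}\spl\Blo_\cO^{\rho',d'}$ and $(\Blo_\cO^{\rho,d})_\0\spl(\Blo_\cO^{\rho',d'})_\0$;
\item[(iii)] $\Blo_\kk^{\rho,d}$ and $\Blo_\kk^{\rho',d'}$ are derived equivalent $\kk$-algebras, and so are their even parts.
\end{enumerate}
\end{Named}

\begin{Named}{Theorem C}
Let $d>0$. If $N(\rho)+N(\rho')$ is odd and $(-1)^{N(\rho')}\De(\rho)\De(\rho')$ is a square in $\kk$, then $\Blo_\cO^{\rho,d}\spl(\Blo_\cO^{\rho',d})_\0$.
\end{Named}

If $\kk\supseteq\F_{p^2}$, the conditions on $\De$ are automatic, so all the Kessar--Schaps equivalences can be taken splendid and defined over $\cO$. For particular pairs of blocks, source algebra equivalences over large coefficient rings were known, see \cite{KS,LS}. At the level of characters, Galois equivariant bijections between spin blocks are studied by Brunat and Nath \cite{BN}.

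Given any $\rho$, we find a $d$-Rouquier core $\rho'$ which satisfies condition (i) with $\kk=\Fp$. For $0<d<p$, Theorem A is then the chain
\begin{align*}
\Blo_\cO^{\rho,d}&\spl\Blo_\cO^{\rho',d}&&(\text{by Theorem B})\\
&\spl\blo_\cO^{\rho',d}&&(\text{by Du--Huang})\\
&\spl\blo_\cO^{\rho,d}&&(\text{by Lemma~\ref{LBrauer}}),
\end{align*}
together with the same chain for the even parts.

\subsection{Clifford twists and descent}
The pair $\be(\rho):=(N(\rho),\De(\rho))$ defines an element of the Brauer--Wall group $\BW(\Fp)$, which has order four. Theorems B and C come from a single statement about superalgebras, in which `splendid Rickard superequivalence' is understood as in \S\ref{SSSplendid}.

\begin{Named}{Theorem D}
Let $\rho,\rho'$ be $\bar p$-cores, $d\geq 0$, and let $C$ be a central simple $\Fp$-superalgebra of class $\be(\rho')-\be(\rho)$. Then $\Blo_\Fp^{\rho',d}$ and $\Blo_\Fp^{\rho,d}\otimes C$ are splendidly Rickard superequivalent.
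\end{Named}

The complexes of \cite{BK,ELV} live over quiver Hecke superalgebras. They reach the group algebras through the isomorphism of Kang, Kashiwara and Tsuchioka \cite{KKT}, which involves square roots and so does not respect $\Fp$-structures. We make no use of the differentials. We show that any invertible complex built from $i$-induction and $i$-restriction is determined, up to parity shift, by a sequence of integers (Theorem~\ref{TRigid}). The Frobenius twist of such a complex has the same sequence. The remaining ambiguity, the parity shift, is settled by computing the Brauer--Wall classes of the irreducible supermodules (Proposition~\ref{PSimple}), and Lang's theorem then gives a complex over $\Fp$.

The filtration used in Theorem~\ref{TRigid} goes back to \cite{CR}, and the theorem is modelled on the uniqueness of perverse equivalences \cite{CR2}. Here it has to be proved in the homotopy category of bimodules, since splendidness is not visible in the derived category. The Brauer--Wall group was applied to ordinary spin characters by Turull \cite{Tu}.

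\section{Background material}

\subsection{Basic notation}\label{SSNot}
Unless $p=2$ is mentioned explicitly, we use the following notation.
\begin{itemize}
\item $p=2\ell+1$ is an odd prime and $I=\{0,1,\dots,\ell\}$. The field $\kk$ has characteristic $p$, and is the residue field of $\cO$ when $\cO$ is present.
\item $\al_i$, $h_i$, $\La_0$, $Q_+$, $W$ and $(\cdot|\cdot)$ are the simple roots, simple coroots, basic weight, positive root cone, Weyl group and invariant form of type $A_{2\ell}^{(2)}$, as in \cite[\S\S2.1, 2.4]{KL1}. The null root is $\de=2\al_0+\dots+2\al_{\ell-1}+\al_\ell$.
\item A node in column $s$ of a Young diagram has residue $i\in I$ if $s-1$ is congruent to $i$ or to $p-1-i$ modulo $p$. We write $\cont(\la)=\sum_i m_i\al_i$ if $\la$ has $m_i$ nodes of residue $i$.
\item $\Xi$ is the set of all $\cont(\rho)+d\de$ with $\rho$ a $\bar p$-core and $d\geq0$.
\end{itemize}
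A $\bar p$-core is strict and has no part divisible by $p$. A strict partition has $\bar p$-core $\rho$ and $\bar p$-weight $d$ if and only if its content is $\cont(\rho)+d\de$. The map $\rho\mapsto\La_0-\cont(\rho)$ is a bijection from the $\bar p$-cores to $W\La_0$. See \cite[\S\S2.3, 3.1]{KL1} for these facts. Since $W$ fixes $\de$, the weight $d=d(\theta)$ of $\theta=\cont(\rho)+d\de$ satisfies
\begin{equation}\label{EWeight}
(\La_0-\theta\,|\,\La_0-\theta)=(\La_0|\La_0)-2d(\theta)(\La_0|\de),\qquad\text{where }(\La_0|\de)>0.
\end{equation}

\subsection{Supermodules and complexes}
Supermodules are finite dimensional and homomorphisms are even, unless we say otherwise. The symbols $\otimes$ for superalgebras and $\boxtimes$ for outer tensor products of bisupermodules follow the usual sign rule. The parity shift $\Pi U$ of a bisupermodule $U$ is obtained by reversing the parity and multiplying the left action of $a$ by $(-1)^{|a|}$. There are natural isomorphisms $\Pi U\otimes_AV\cong\Pi(U\otimes_AV)\cong U\otimes_A\Pi V$.

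We denote by $\add U$ the class of direct summands of finite direct sums of copies of $U$ \emph{and} $\Pi U$, and write
$$
U\approx V\quad\text{if}\quad \add U=\add V.
$$
This relation is preserved by tensor products and by restriction.

Complexes are bounded and cohomologically graded, and $\simeq$ means homotopy equivalence. Let $\mathscr A$ be a Hom-finite Krull--Schmidt category. A complex over $\mathscr A$ is \emph{minimal} if its differentials lie in the radical of $\mathscr A$. Every complex is the direct sum of a minimal one and a contractible one, homotopy equivalent minimal complexes are isomorphic, and the homotopy category $K^b(\mathscr A)$ is Krull--Schmidt. We call a complex a \emph{stalk} if it is homotopy equivalent to an object in degree $0$. A direct summand of a stalk is a stalk.

\begin{Lemma}\label{LMin}
Let $Z\neq0$ be a minimal complex whose extreme non-zero terms are $Z^a$ and $Z^b$, with $a\leq b$.
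\begin{enumerate}
\item[(i)] The natural chain maps $Z^b[-b]\to Z$ and $Z\to Z^a[-a]$ are non-zero in $K^b(\mathscr A)$.
\item[(ii)] Suppose that $\mathscr A$ has a parity shift and all terms of $Z$ lie in $\add U$, with $U$ indecomposable. Then $\Hom_{K^b(\mathscr A)}(Z,\Pi^\eps Z[b-a])\neq0$ for some $\eps\in\Z/2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
All components of a null-homotopic map between minimal complexes lie in the radical. This gives (i). In (ii), for suitable $\eps$ there is a map $Z^a\to\Pi^\eps Z^b$ which is an isomorphism between two indecomposable summands. Extended by zero, it is a chain map with a component outside the radical.
\end{proof}

\subsection{Central simple superalgebras}\label{SSCSS}
We recall some results of Wall \cite{Wa}, see also \cite[Chapters IV, V]{Lam}. A central simple $\kk$-superalgebra $C$ has a \emph{class} $(\eps,a)\in\Z/2\times\kk^\times/(\kk^\times)^2$, defined as follows.
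\begin{itemize}
\item If $C$ is central simple as an algebra, then $\eps=\0$. There is an even unit $u$ with $uxu^{-1}=(-1)^{|x|}x$, and $a=u^2$. If $C_\1\neq0$, then $C_\0$ is semisimple with center $\kk\oplus\kk u$.
\item Otherwise $\eps=\1$. The algebra $C$ is semisimple with center $\kk\oplus\kk u$, where $u$ is an odd unit, and $a=u^2$. The algebra $C_\0$ is central simple.
\end{itemize}
Tensor product corresponds to the group law
\begin{equation}\label{EBW}
(\eps,a)+(\eps',a')=(\eps+\eps',(-1)^{\eps\eps'}aa'),
\end{equation}
and $C\otimes C^\sop\cong\End_\kk(C)$. If $\kk$ is finite or algebraically closed, two central simple superalgebras are Morita superequivalent if and only if they have the same class. The classes then form the \emph{Brauer--Wall group} $\BW(\kk)$, and class zero consists of the matrix superalgebras $\End_\kk(V)$.

For $a\in\kk^\times$, let $\cC(a)$ be generated by an odd element $c$ with $c^2=a$. It has class $(\1,a)$. The Clifford superalgebra $\cC_n=\cC(1)^{\otimes n}$ has generators $c_1,\dots,c_n$.

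\begin{Lemma}\label{LRes}
Let $T,T'$ be superalgebras, $C,C'$ be central simple superalgebras, and $A=T\otimes C$. Let $U,V$ be $(A,T')$-bisupermodules, and let $\Res$ denote restriction to $(T,T')$.
\begin{enumerate}
\item[(i)] $U'\otimes_AU\approx U'\otimes_TU$ for any bisupermodule $U'$ with a right action of $A$.
\item[(ii)] $U\approx V$ if and only if $\Res U\approx\Res V$.
\item[(iii)] If $Z$ is an invertible $(C',C)$-bisupermodule, then $\Res((T\boxtimes Z)\otimes_AU)\approx\Res U$.
\end{enumerate}
The same holds with left and right interchanged.
\end{Lemma}
\begin{proof}
Any two non-zero supermodules over a simple superalgebra are related by $\approx$. Applying this to $C\otimes C^\sop$, we get $C\otimes_\kk C\approx C$ as $(C,C)$-bisupermodules. Hence $A\otimes_TA\approx A$, which gives (i). In particular $A\otimes_T\Res U\approx U$, which gives (ii). For (iii), $Z\approx C$ as right $C$-supermodules, so $T\boxtimes Z\approx A$ as $(T,A)$-bisupermodules.
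\end{proof}

\subsection{Splendid equivalences and superequivalences}\label{SSSplendid}
Let $B$ and $B'$ be sums of blocks of $RG$ and $RG'$, where $R\in\{\cO,\kk\}$. Call an $(RG',RG)$-bimodule \emph{splendid} if it is a $p$-permutation $R[G'\times G]$-module which is projective on each side. Equivalently, its indecomposable summands have trivial sources and twisted diagonal vertices. Splendid bimodules are closed under direct sums, summands and tensor products. As in \cite{BM}, we write $B\spl B'$ if there is a complex $X$ of splendid $(B',B)$-bimodules with $X\otimes_BX^*\simeq B'$ and $X^*\otimes_{B'}X\simeq B$. It suffices that $X$ has some inverse up to homotopy: the algebras are symmetric, so $X^*\otimes_{B'}-$ is adjoint to $X\otimes_B-$, and any inverse is homotopy equivalent to $X^*$.

\begin{Remark}
Some authors ask that all vertices lie, up to conjugacy, in the graph of one isomorphism between defect groups. For blocks over an algebraically closed field this is automatic once contractible summands are removed \cite[Theorem 1.3]{BM}. The spin blocks of positive defect and their Brauer correspondents remain blocks over $\bar\kk$, and field extension preserves vertices, so the two definitions agree for them.
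\end{Remark}

The next lemma is Rickard's \cite[Theorem 5.2]{Ri}. We repeat the argument to show that the size of $\cO$ plays no role.

\begin{Lemma}\label{LLift}
Let $B,B'$ be sums of blocks over $\cO$. If $\kk\otimes_\cO B\spl\kk\otimes_\cO B'$, then $B\spl B'$.
\end{Lemma}
\begin{proof}
Let $X$ give the equivalence over $\kk$, and let $\pi$ be a uniformizer. Both $p$-permutation modules and homomorphisms between them lift to $\cO$. Lift the terms of $X$, and let $\partial$ be a lift of the differential with $\partial^2\equiv0\pmod{\pi^s}$. Then $\pi^{-s}\partial^2$ reduces to a chain map $X\to X[2]$, which is null-homotopic as $X$ is invertible. If $h$ lifts a homotopy, then $(\partial-\pi^sh)^2\equiv0\pmod{\pi^{s+1}}$. In the limit we get a complex $\hat X$ lifting $X$. The cones of the unit and counit of the adjunction between $\hat X$ and $\hat X^*$ are complexes of $p$-permutation modules with contractible reductions. If $h$ lifts a contracting homotopy, then $\partial h+h\partial$ is congruent to $1$ and so invertible. Thus both cones are contractible.
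\end{proof}

Now let $G$ come with a homomorphism to $\Z/2$, with kernel $G_\0$, so that $\kk G$ is a superalgebra. Let $B=\kk Ge$ for an even central idempotent $e$. Consider superalgebras $A=B\otimes C$ and $A'=B'\otimes C'$, where $B'=\kk G'e'$ is of the same kind and $C,C'$ are central simple. An $(A',A)$-bisupermodule is \emph{splendid} if its underlying $(\kk G',\kk G)$-bimodule is. We say that $A$ and $A'$ are \emph{splendidly Rickard superequivalent}, and write $A\sspl A'$, if there are complexes $X,Y$ of splendid bisupermodules with $X\otimes_AY\simeq A'$ and $Y\otimes_{A'}X\simeq A$.

\begin{Lemma}\label{LSuper}
\begin{enumerate}
\item[(i)] The relation $\sspl$ is transitive, and is preserved by field extension and by tensoring with a central simple superalgebra.
\item[(ii)] If $C$ and $C'$ are Morita superequivalent, then $B\otimes C\sspl B\otimes C'$.
\item[(iii)] Let $G\neq G_\0$ and $G'\neq G'_\0$. If $B\sspl B'$, then $B\spl B'$ and $B_\0\spl B'_\0$. If $B\otimes\cC(-1)\sspl B'$, then $B\spl B'_\0$.
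\end{enumerate}
\end{Lemma}
\begin{proof}
On underlying bimodules $\Pi$ is the twist by a character of order at most $2$, so it preserves splendidness. Transitivity now follows from Lemma~\ref{LRes}(i). The rest of (i) holds because $X\boxtimes C$ restricts to a sum of copies of $X$ and $\Pi X$. For (ii) use $B\boxtimes Z$, with $Z$ an invertible $(C',C)$-bisupermodule.

In (iii), forgetting the parity gives $B\spl B'$. If a superalgebra $A$ has an odd unit, then $(U\otimes_AV)_\0\cong U_\0\otimes_{A_\0}V_\0$ naturally in $U$ and $V$, see \cite[\S2.2]{KL1}. So the even parts of mutually inverse complexes are mutually inverse. This gives $B_\0\spl B'_\0$. It also gives the last claim, because $x\mapsto x\otimes c^{|x|}$ is an algebra isomorphism $B\to(B\otimes\cC(-1))_\0$ which is the identity on $B_\0$, and splendidness can be tested on $G'_\0\times G_\0$.
\end{proof}

\section{Blocks of double covers over the prime field}

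\subsection{Spin characters and spin blocks}\label{SSBlocks}
We set $\tS_0=\tS_1=\langle z\rangle$ and $e_z=(1-z)/2$. Let $n\geq2$ and let $\la$ be a strict partition of $n$. We need the following results of Schur, see \cite[Chapter 8]{HH}. The self-associate spin character $\chi^\la$ of $\tS_n$ is rational valued. If $N(\la)$ is odd, then $\chi^\la=\chi^\la_++\chi^\la_-$ is a sum of two irreducible characters, which have the same irreducible restriction to $\tA_n$. If $N(\la)$ is even, then $\chi^\la$ is irreducible, and its restriction to $\tA_n$ is a sum $\chi^\la_++\chi^\la_-$ of two irreducible characters. This accounts for all irreducible spin characters of both groups. In either case,
\begin{equation}\label{ESchur}
\text{$\chi^\la_+-\chi^\la_-$ vanishes outside cycle type $\la$ and takes values in $\Q\cdot\sqrt{\De(\la)}$.}
\end{equation}
(The formulas of \cite{HH} are for $\eta=-1$. Changing $\eta$ multiplies the values on odd elements by $\pm\sqrt{-1}$.)

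For $\theta=\cont(\rho)+d\de\in\Xi$ and $n=|\rho|+dp$, let $e_\theta$ be the central idempotent of $\Q\tS_n$ belonging to the $\chi^\la$ with $\cont(\la)=\theta$. It is even. The following facts are due to Humphreys, Cabanes and Kessar, and are collected in \cite[\S5.2]{KL1}. The idempotent $e_\theta$ is $p$-integral, so $\Blo_R^{\rho,d}:=R\tS_ne_\theta$ is defined. The superalgebra $\Blo_\F^{\rho,d}$ is indecomposable, and a Sylow $p$-subgroup $D_d$ of $\tS_{dp}$ is a defect group of its blocks. If $d>0$, then $\Blo_\F^{\rho,d}$ and its even part are single blocks, both with defect group $D_d$. In that case, letting $D_d$ act on the last $dp$ letters, the Brauer correspondents are
\begin{equation}\label{EBrauer}
\blo_R^{\rho,d}=RN_{\tS_n}(D_d)\,e_{\cont(\rho)}\cong\Blo_R^{\rho,0}\otimes RN_{\tS_{dp}}(D_d)e_z
\end{equation}
and its even part. The isomorphism holds because $D_d$ has no fixed point among these $dp$ letters.

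We abbreviate $\cT_\theta:=\Blo_\Fp^{\rho,d}$, and put $e_\theta=0$ and $\cT_\theta=0$ for $\theta\notin\Xi$. A superscript $\F$ denotes extension of scalars to $\F$. The superalgebra $\cT_\theta^\F$ has $\mu(d)$ irreducible supermodules up to parity shift, where $\mu(d)$ is the number of $\ell$-multipartitions of $d$ \cite[\S\S3.1, 5.3]{KL1}.

\subsection{Combinatorics}
Define an additive map $\ga:Q_+\to\BW(\Fp)$ by
$$
\ga(\al_0):=0,\qquad\ga(\al_i):=\big(\1,\,2\eta\, i(i+1)\big)\quad(1\leq i\leq\ell).
$$
For a strict partition $\la$ with no part divisible by $p$, put $\be(\la):=(N(\la),\De(\la))\in\BW(\Fp)$.

\begin{Lemma}\label{LContent}
For such $\la$ we have $\be(\la)=\ga(\cont(\la))$.
\end{Lemma}
\begin{proof}
Put $[N,a]:=(N,(-1)^{N(N-1)/2}a)$. By \eqref{EBW}, this is a homomorphism $\Z\times\Fp^\times\to\BW(\Fp)$. So $\be(\la)=\sum_j[\la_j-1,(2\eta)^{\la_j-1}\la_j]$, and we may assume that $\la=(l)$. Both sides vanish for $l=1$. Suppose $l$ and $l+1$ are prime to $p$. Passing from $l$ to $l+1$ adds $[1,2\eta\, l(l+1)]$ to the left side. It adds the same to the right side, because the new node has residue $i\neq0$ with $i(i+1)\equiv l(l+1)\pmod p$. Passing from $l=sp-1$ to $l=sp+1$ adds $[2,-1]=0$ to the left side, and the two new nodes have residue $0$.
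\end{proof}

For $b=(b_1,\dots,b_\ell)\in\Z_{\geq0}^\ell$, let $\rho(b)$ be the $\bar p$-core with parts $j+sp$, for $1\leq j\leq\ell$ and $0\leq s<b_j$. It is \emph{$d$-Rouquier} if $b_1\geq d$ and $b_j-b_{j-1}\geq d-1$ for $1<j\leq\ell$ \cite[\S4.1]{KL1}.

\begin{Lemma}\label{LRouquier}
For each $d>0$, every element of $\BW(\Fp)$ equals $\be(\rho)$ for some $d$-Rouquier $\bar p$-core $\rho$.
\end{Lemma}
\begin{proof}
The product of the parts of $\rho(b)$ is congruent to $\prod_jj^{b_j}$ modulo $p$, and
$$
N(\rho(b))=\sum_{j=1}^\ell\Big((j-1)b_j+p\binom{b_j}2\Big).
$$
So $\be(\rho(b))$ depends only on $b$ modulo $8$. Every class modulo $8$ contains a $b$ with $\rho(b)$ being $d$-Rouquier, so we may ignore that condition.

As $b_1$ runs through $1,2,3,4$ with the other $b_j$ fixed, $N(\rho(b))$ takes all values modulo $4$, and the product of the parts stays the same modulo $p$. If $-1$ is a non-square in $\Fp$, this gives all four classes. If $-1$ is a square, some $j$ with $2\leq j\leq\ell$ is a non-square, and we get all four classes by also letting $b_j$ take the values $0$ and $1$.
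\end{proof}

\subsection{Irreducible supermodules}
Let $\sigma$ be the Frobenius automorphism of $\F$. For a module $U$ over the extension to $\F$ of an $\Fp$-algebra, we have the twist ${}^\sigma U:=\F\otimes_{\F,\sigma}U$. Twisting commutes with direct sums, tensor products and $\Pi$, and it fixes the isomorphism class of anything defined over $\Fp$.

The radical of $\cT_\theta$ is a superideal, and the quotient is a direct product of simple superalgebras, which we call the \emph{simple factors} of $\cT_\theta$.

\begin{Proposition}\label{PSimple}
For $\theta\in\Xi$, every simple factor of $\cT_\theta$ is a central simple $\Fp$-superalgebra of class $\ga(\theta)$.
\end{Proposition}
\begin{proof}
This is clear for $n\leq1$, so let $n\geq2$. Let $S$ be a simple factor and $L$ an irreducible $S^\F$-supermodule. The Brauer character of $L$, as an $\F\tS_n$-module, is an integral combination of restrictions of irreducible characters belonging to $e_\theta$. It is invariant under tensoring with the sign character. Averaging, we write it as a rational combination of restrictions of the $\chi^\la$, so it is rational valued. Hence $\sigma$ fixes each simple factor of the superalgebra $S^\F$. As $S$ is simple, $\sigma$ also permutes these factors transitively. Therefore $S^\F$ is a simple superalgebra, and $S$ is central simple. Let $(\eps,a)$ be its class.

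If $\eps=\1$, put $G=\tS_n$ and $S'=S$, and let $*$ denote tensoring with the sign character. If $\eps=\0$, put $G=\tA_n$ and $S'=S_\0$, and let $*$ denote conjugation by an odd element of $\tS_n$. In both cases $S'$ is a semisimple quotient algebra of $\Fp Ge_\theta$ with center $\Fp[u]/(u^2-a)$, and $*$ sends $u$ to $-u$. So $(S')^\F$ has two simple modules. Their Brauer characters $\varphi_+,\varphi_-$ are interchanged by $*$. They are fixed by $\sigma$ if $a$ is a square, and interchanged by $\sigma$ otherwise.

The non-trivial orbits of $*$ on the irreducible characters of $G$ belonging to $e_\theta$ are the pairs $\{\chi^\la_+,\chi^\la_-\}$ with $\cont(\la)=\theta$ and $N(\la)\equiv\eps\pmod2$. Thus the non-zero function $\varphi_+-\varphi_-$ is a rational combination of the restrictions of the corresponding $\chi^\la_+-\chi^\la_-$ to $p$-regular elements. By \eqref{ESchur}, only those $\la$ with no part divisible by $p$ contribute. By Lemma~\ref{LContent}, they all satisfy $(N(\la),\De(\la))=\ga(\theta)$. At least one of them occurs, so $\ga(\theta)=(\eps,a')$ for some $a'$.

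Frobenius acts on Brauer characters by raising $p'$-roots of unity to the $p$th power. This multiplies each of the relevant $\sqrt{\De(\la)}$, and hence $\varphi_+-\varphi_-$, by the Legendre symbol $(\frac{a'}p)$. So $a$ is a square if and only if $a'$ is.
\end{proof}

\begin{Corollary}\label{CCount}
Let $d>0$ and $\be(\rho)+d\ga(\de)=(\eps,a)$; in particular $\eps\equiv N(\rho)+d\pmod 2$. The numbers of simple modules of the algebras $\Blo_\kk^{\rho,d}$ and $(\Blo_\kk^{\rho,d})_\0$ form the pair
$$
\begin{cases}
(\mu(d),\,\mu(d))&\text{if $a$ is not a square in $\kk$},\\
(\mu(d),\,2\mu(d))&\text{if $a$ is a square in $\kk$ and $\eps=\0$},\\
(2\mu(d),\,\mu(d))&\text{if $a$ is a square in $\kk$ and $\eps=\1$}.
\end{cases}
$$
\end{Corollary}
\begin{proof}
By Lemma~\ref{LContent} and Proposition~\ref{PSimple}, the quotient of $\Blo_\kk^{\rho,d}$ by a nilpotent superideal is a product of $\mu(d)$ central simple $\kk$-superalgebras of class $(\eps,a)$, each with non-zero odd part. Now use the description of their centers in \S\ref{SSCSS}.
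\end{proof}

For each $\theta\in\Xi$ we fix a central simple $\Fp$-superalgebra $C_\theta$ of class $-\ga(\theta)$ and set
$$
A_\theta:=\cT_\theta\otimes C_\theta.
$$
For $\theta\notin\Xi$ we set $A_\theta=0$. By Proposition~\ref{PSimple}, the simple factors of $A_\theta$ are matrix superalgebras over $\Fp$. Thus:

\begin{Corollary}\label{CSplit}
Every irreducible $A_\theta^\F$-supermodule $L$ satisfies ${}^\sigma L\cong L\not\cong\Pi L$.
\end{Corollary}

\section{Quiver Hecke superalgebras}
In this section the ground field is $\F$.

\subsection{Kang--Kashiwara--Tsuchioka isomorphism}\label{SSKKT}
Let $R_\theta$ be the quiver Hecke superalgebra of type $A_{2\ell}^{(2)}$, with generators $e(\boldsymbol i),y_r,\psi_r$ as in \cite[\S3.1]{KL1}, and let $H_\theta:=R_\theta^{\La_0}$ be its level one cyclotomic quotient. It is non-zero exactly for $\theta\in\Xi$. Fix $i\in I$. For $\theta'=\theta+\al_i$ we have the bisupermodules of $i$-induction and $i$-restriction
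$$
F:=H_{\theta'}e_{\theta,\al_i},\qquad E:=e_{\theta,\al_i}H_{\theta'},
$$
on which $H_\theta$ acts through the natural homomorphism $\zeta:H_\theta\to e_{\theta,\al_i}H_{\theta'}e_{\theta,\al_i}$.

Let $\theta=\sum_jm_j\al_j$ have height $n$, and put $S_\theta:=\cT_\theta^\F\otimes\cC_n$. We combine the Sergeev isomorphism with \cite[Theorems 3.13, 5.4]{KKT}, as is done in \cite[\S5.3]{KL1}. This gives an even idempotent $f_\theta\in S_\theta$ such that
\begin{equation}\label{EKKT}
S_\theta f_\theta S_\theta=S_\theta\qquad\text{and}\qquad f_\theta S_\theta f_\theta\cong H_\theta\otimes\cC_{m_0}.
\end{equation}
In particular, $H_\theta$ is an indecomposable superalgebra for $\theta\in\Xi$. Let $\iota_\theta:H_\theta\to f_\theta S_\theta f_\theta$ be the resulting embedding.

The maps just quoted are defined on generators by formulas which do not depend on $n$, so they respect the inclusions $\F\tS_ne_z\otimes\cC_n\subseteq\F\tS_{n+1}e_z\otimes\cC_{n+1}$. (See also \cite[\S6]{BS}, where the construction is carried out with natural transformations of induction functors.) Explicitly, for $g:=\iota_{\theta'}(e_{\theta,\al_i})$ and $x\in H_\theta$ we have
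\begin{equation}\label{ETower}
\iota_{\theta'}(\zeta(x))=\iota_\theta(x)g=g\iota_\theta(x),\qquad
f_\theta e_{\theta'}=\begin{cases}g&\text{if $i=0$},\\ g+c_{n+1}gc_{n+1}&\text{if $i\neq0$},\end{cases}
\end{equation}
the last sum being orthogonal. Its two terms correspond to the two labels $i,i'$ lying over $i$ in the quiver Hecke--Clifford superalgebra.

On the group side we have the following bisupermodules, all defined over $\Fp$:
\begin{align*}
F_\cT&:=e_{\theta'}\F\tS_{n+1}e_\theta,&F_A&:=A_{\theta'}^\F\otimes_{\cT_{\theta'}^\F}F_\cT\otimes_{\cT_\theta^\F}A_\theta^\F,\\
E_\cT&:=e_\theta\F\tS_{n+1}e_{\theta'},&E_A&:=A_\theta^\F\otimes_{\cT_\theta^\F}E_\cT\otimes_{\cT_{\theta'}^\F}A_{\theta'}^\F.
\end{align*}
They are splendid, since $F_\cT$ and $E_\cT$ are direct summands of $\F\tS_{n+1}$.

\begin{Proposition}\label{PTransport}
There are invertible $(A_\theta^\F,H_\theta)$-bisupermodules $M_\theta$, for $\theta\in\Xi$, such that
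$$
M_{\theta'}\otimes_{H_{\theta'}}F\otimes_{H_\theta}M_\theta^{-1}\approx F_A
\qquad\text{and}\qquad
M_\theta\otimes_{H_\theta}E\otimes_{H_{\theta'}}M_{\theta'}^{-1}\approx E_A
$$
whenever $\theta$ and $\theta'=\theta+\al_i$ lie in $\Xi$.
\end{Proposition}
\begin{proof}
By \eqref{EKKT}, $S_\theta f_\theta\boxtimes\cC_{m_0}$ is an invertible bisupermodule over $\cT_\theta^\F\otimes\cC_{n+m_0}$ and $H_\theta\otimes\cC_{2m_0}$. Over $\F$, the superalgebra $\cC_{2m_0}$ is Morita superequivalent to $\F$. Also $\cC_{n+m_0}$ is Morita superequivalent to $C_\theta^\F$, because the first component of $\ga(\theta)$ is $n-m_0$ modulo $2$. Composing with these two superequivalences gives $M_\theta$. By Lemma~\ref{LRes}(iii), after restricting $A_\theta^\F$ to $\cT_\theta^\F$ we have
$$
M_\theta\approx S_\theta f_\theta\qquad\text{and}\qquad M_\theta^{-1}\approx f_\theta S_\theta.
$$

Now we compute with $(\cT_{\theta'}^\F,H_\theta)$-bisupermodules. Using \eqref{ETower},
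\begin{align*}
M_{\theta'}\otimes_{H_{\theta'}}F&\approx S_{\theta'}f_{\theta'}\otimes_{H_{\theta'}}H_{\theta'}e_{\theta,\al_i}\cong S_{\theta'}g,\\
F_A\otimes_{A_\theta^\F}M_\theta&\approx F_\cT\otimes_{\cT_\theta^\F}S_\theta f_\theta\cong(F_\cT\boxtimes\cC_n)f_\theta\approx(F_\cT\boxtimes\cC_{n+1})f_\theta=S_{\theta'}f_\theta.
\end{align*}
If $i=0$, then $S_{\theta'}f_\theta=S_{\theta'}g$. If $i\neq0$, then $S_{\theta'}f_\theta=S_{\theta'}g\oplus S_{\theta'}gc_{n+1}$. The second summand is isomorphic to $\Pi(S_{\theta'}g)$, because $c_{n+1}$ is an odd unit supercommuting with $S_\theta$. By Lemma~\ref{LRes}(ii), $M_{\theta'}\otimes F\approx F_A\otimes M_\theta$ as $(A_{\theta'}^\F,H_\theta)$-bisupermodules. This is the first claim. Interchanging left and right gives $E\otimes M_{\theta'}^{-1}\approx M_\theta^{-1}\otimes E_A$, which is the second.
\end{proof}

\subsection{Supercategorification and Rickard complexes}\label{SSCat}
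Until the end of \S\ref{SSRigid} we fix $i\in I$ and $\theta\in\Xi$ with
$$
k:=\langle h_i,\La_0-\theta\rangle>0.
$$
For $w\in k+2\Z$ put $\theta_w:=\theta+\frac{k-w}2\al_i$, so that $\langle h_i,\La_0-\theta_w\rangle=w$. Let $H_w:=H_{\theta_w}$, which is zero for all but finitely many $w$, and let $1_w$ be its regular bisupermodule. Thus $F$ lowers $w$ by $2$, and $E$ raises it by $2$. We drop subscripts on tensor products over the $H_w$. A \emph{word} is a tensor product of $E$'s and $F$'s, the empty word being $1_w$. Let $\cW(w',w)$ be the category of direct summands of finite direct sums of words from $w$ to $w'$ and their parity shifts. It is a full subcategory of the $(H_{w'},H_w)$-bisupermodules.

We use the following three results.

\smallskip
\noindent(C1) \cite[Theorems 8.9, 9.6]{KKO}. The bisupermodules $E$ and $F$ are projective on both sides. In the split Grothendieck group, taken modulo $[\Pi U]=[U]$, we have
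$$
[EF1_w]-[FE1_w]=w\,[1_w].
$$
This group is free on the indecomposable bisupermodules up to parity shift.

\smallskip
\noindent(C2) \cite{KKO}, \cite[\S16]{BK}, \cite{ELV}. The graded bisupermodules $E,F$, together with the dots, the crossings and the induction--restriction adjunction, satisfy the defining relations of the Kac--Moody $2$-category of $\mathfrak{sl}_2$ if $i\neq0$, and of its odd analogue if $i=0$.

\smallskip
\noindent(C3) \cite{CR}, \cite[\S5]{Ro} in the even case; \cite[Theorem 15.5]{BK}, \cite{ELV} in the odd case. For any integrable idempotent complete $2$-representation of either $2$-category, the Rickard complex induces an equivalence between the bounded homotopy categories in weights $k$ and $-k$. The terms of this complex are direct summands of shifted words.

\smallskip
Call $X\in K^b(\cW(-k,k))$ \emph{invertible} if there is $Y\in K^b(\cW(k,-k))$ with $X\otimes Y\simeq1_{-k}$ and $Y\otimes X\simeq1_k$.

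\begin{Lemma}\label{LExists}
There is an invertible complex in $K^b(\cW(-k,k))$.
\end{Lemma}
\begin{proof}
Keep the $\Z$-gradings during this proof, and forget them at the end. The relations in (C2) are relations between bimodule homomorphisms. So, for fixed $w_0$, the categories $\cW(w,w_0)$ form an integrable idempotent complete $2$-representation, with $E$ and $F$ acting by tensoring on the left. By (C3), the Rickard complex $X$ gives an equivalence $K^b(\cW(k,w_0))\to K^b(\cW(-k,w_0))$. Taking $w_0=-k$, we find $Y$ with $X\otimes Y\simeq1_{-k}$. Then $X\otimes Y\otimes X\simeq X$, and taking $w_0=k$ gives $Y\otimes X\simeq1_k$.
\end{proof}

\subsection{Divided powers}
The bisupermodule $F^r1_w=H_{w-2r}e_{\theta_w,r\al_i}$ has a right action of the even or odd nil-Hecke algebra $R_{r\al_i}$, which supercommutes with that of $H_w$. This algebra is an $r!\times r!$ matrix algebra over the even or odd symmetric polynomials, with homogeneous matrix units \cite[\S2]{KhL}, \cite[\S2]{EKL}. So there is a bisupermodule $F^{(r)}1_w$ such that
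\begin{equation}\label{EDiv}
F^r1_w\ \text{is a direct sum of $r!$ bisupermodules, each isomorphic to $F^{(r)}1_w$ or $\Pi F^{(r)}1_w$}.
\end{equation}
The next lemma is a superanalogue of a standard fact, cf. \cite[Proposition 5.20]{CR}.

\begin{Lemma}\label{LHead}
If $L$ is an irreducible $H_w$-supermodule, then $F^{(r)}1_w\otimes L$ is zero or has irreducible head.
\end{Lemma}
\begin{proof}
In this proof irreducible supermodules are graded and considered up to shifts, and $\HOM$ includes odd homomorphisms. We use the following facts from \cite[\S6]{KKO}, see \cite[\S\S3.1, 3.2]{KL1}. An irreducible supermodule has only scalar endomorphisms. The algebra $R_{m\al_i}$ has a unique irreducible supermodule $L(i^m)$. If $L$ is an irreducible $R_\nu$-supermodule and $a=\eps_i(L)$ is maximal with $\Res_{\nu-a\al_i,a\al_i}L\neq0$, then this restriction is $K\boxtimes L(i^a)$, where $K$ is irreducible and $\eps_i(K)=0$. The pair $(K,a)$ determines $L$.

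Let $\nu=\theta_w$, and let $(K,a)$ be attached to our $L$. For an irreducible $H_{w-2r}$-supermodule $L'$, put
$$
Q(L'):=\HOM_{R_\nu}(L,e_{\nu,r\al_i}L')\cong\HOM(F^r1_w\otimes L,L').
$$
By \eqref{EDiv}, it suffices to show that $Q(L')\neq0$ for at most one $L'$, and that $\dim Q(L')\leq r!$.

Suppose $Q(L')\neq0$. As an $R_{r\al_i}$-supermodule it contains $L(i^r)$. So $L'$ is a quotient of the induction product $L\circ L(i^r)$, and hence of $K\circ L(i^a)\circ L(i^r)$. Put $m=a+r$. The shuffle lemma gives $\eps_i(L')\leq m$. By adjunction, $\Res_{\nu-a\al_i,m\al_i}L'$ contains $K$ as an $R_{\nu-a\al_i}$-submodule. So the pair attached to $L'$ is $(K,m)$, and $L'$ is unique.

Since $L$ is irreducible, an element of $Q(L')$ is determined by its restriction to $K\boxtimes L(i^a)$. Thus $Q(L')$ embeds in $\HOM_{R_{a\al_i}}(L(i^a),V)$, where $V=L(i^m)$. The supermodule $L(i^a)$ is generated by a vector of top degree, which is killed by $y_1,\dots,y_a$. So $\dim Q(L')$ is at most the dimension of the common kernel of $y_1,\dots,y_a$ on $V$. By uniqueness, $V$ is self-dual with respect to the antiautomorphism fixing the generators. Hence this kernel has the same dimension as $V/(y_1V+\dots+y_aV)$.

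Finally, $V$ is the quotient of the (skew) polynomial representation by the symmetric polynomials of positive degree. It is spanned by the images of the monomials $y_1^{t_1}\cdots y_m^{t_m}$ with $0\leq t_j\leq m-j$, see \cite[\S2]{KhL}, \cite[\S2]{EKL}. The $y_j$ commute up to sign, so $V/(y_1V+\dots+y_aV)$ is spanned by the monomials with $t_1=\dots=t_a=0$. There are $r!$ of these.
\end{proof}

\begin{Lemma}\label{LIndec}
If $H_w\neq0$ and $0\leq r\leq w$, then the bisupermodule $F^{(r)}1_w$ is indecomposable.
\end{Lemma}
\begin{proof}
By (C1) and the usual commutation formula in $U(\mathfrak{sl}_2)$,
$$
[E^rF^r1_w]=\sum_{t=0}^r\binom rt^{2}\,t!\;w(w-1)\cdots(w-t+1)\,[F^{r-t}E^{r-t}1_w].
$$
All coefficients are positive, so
\begin{equation}\label{EUnit}
1_w\in\add(E^rF^r1_w).
\end{equation}

Suppose $F^{(r)}1_w=V_1\oplus V_2$. For an irreducible $L$, the supermodule $F^{(r)}1_w\otimes L$ is non-zero by \eqref{EUnit}, and so indecomposable by Lemma~\ref{LHead}. Hence $V_j\otimes L\neq0$ for exactly one $j$. This divides the irreducible supermodules into two classes, each stable under $\Pi$.

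Let $\xi$ be a short exact sequence whose end terms are irreducible and lie in different classes. The sequences $V_1\otimes\xi$ and $V_2\otimes\xi$ are exact and have one end term zero, so they split. Therefore $E^rF^r1_w\otimes\xi$ splits, and by \eqref{EUnit} so does $\xi$. Thus there are no non-split extensions between the two classes. As $H_w$ is an indecomposable superalgebra, one class is empty. So one of the exact functors $V_j\otimes-$ kills every irreducible supermodule, and that $V_j$ is zero.
\end{proof}

\section{Descent of Rickard complexes}

\subsection{A filtration on words}
We keep the notation of \S\ref{SSCat}. From now on we use the $M_{\theta_w}$ to \emph{identify} bisupermodules over the $H_w$ with bisupermodules over the $A_{\theta_w}^\F$. By Proposition~\ref{PTransport}, we then have $E\approx E_A$ and $F\approx F_A$. It follows that every object of $\cW(w',w)$ is splendid, and that
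\begin{equation}\label{ESigma}
{}^\sigma U\approx U\qquad\text{for every word $U$}.
\end{equation}

For $m\in k+2\Z$, let $\cJ_m$ be the class of direct summands of finite direct sums of objects $U\otimes V$ with $U\in\cW(w',m)$ and $V\in\cW(m,w)$. It is stable under $\Pi$ and under tensoring with words on either side. By \eqref{ESigma}, it is also stable under $\sigma$.

\begin{Lemma}\label{LFilt}
Let $m=w'+2s$ with $s\geq0$.
\begin{enumerate}
\item[(i)] Every indecomposable object of $\cW(w',m)$ lies in $\add(F^{(s)}1_m)$ or in $\cJ_{m+2}$.
\item[(ii)] Every object of $\cW(w',w)\cap\cJ_m$ lies in $\add(F^{(s)}1_m\otimes V)$ for some $V\in\cW(m,w)$.
\item[(iii)] $1_k\notin\cJ_{k+2}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By (C1), the class of a word from $m$ to $w'$ is an integral combination of the classes $[F^{s+b}E^b1_m]$ with $b\geq0$. So each indecomposable summand of the word lies in $\add(F^{s+b}E^b1_m)$ for some $b$. Together with \eqref{EDiv}, this proves (i) and (ii).

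Suppose $1_k\in\cJ_{k+2}$. Then $\theta-\al_i\in\Xi$, and $A_\theta^\F\in\add(F_A\otimes V)$ for some $V$ by (ii). Restricting, we get $\cT_\theta^\F\in\add(F_\cT\otimes V)$, the tensor product now being over $\cT_{\theta-\al_i}^\F$. So every $\cT_\theta^\F$-module is a direct summand of a module induced from a $\cT_{\theta-\al_i}^\F$-module. Applying this to an indecomposable module whose vertex is a defect group, we get $|D_{d(\theta)}|\leq|D_{d(\theta-\al_i)}|$, that is, $d(\theta)\leq d(\theta-\al_i)$. On the other hand,
$$
(\La_0-\theta+\al_i\,|\,\La_0-\theta+\al_i)-(\La_0-\theta\,|\,\La_0-\theta)=(k+1)(\al_i|\al_i)>0,
$$
so $d(\theta-\al_i)<d(\theta)$ by \eqref{EWeight}. This contradiction proves (iii).
\end{proof}

\subsection{Uniqueness of invertible complexes}\label{SSRigid}
Let $r\geq0$ and $m=k+2r$. Put
$$
U_r:=F^{(r)}1_m\in\cW(k,m),\qquad U_r':=F^{(k+r)}1_m\in\cW(-k,m).
$$
Since $k+r\leq m$, both are indecomposable by Lemma~\ref{LIndec}, unless $H_m=0$.

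Let $\bW(\pm k,m)$ be the quotient of $\cW(\pm k,m)$ by the morphisms which factor through an object of $\cJ_{m+2}$. This is a Krull--Schmidt category, whose indecomposable objects are those of $\cW(\pm k,m)$ not in $\cJ_{m+2}$. The quotient functor sends minimal complexes to minimal complexes. By Lemma~\ref{LFilt}(i),
\begin{equation}\label{EQuot}
\bW(k,m)=\add U_r\qquad\text{and}\qquad\bW(-k,m)=\add U_r'.
\end{equation}
Call $r$ \emph{essential} if $U_r\notin\cJ_{k+2r+2}$. By Lemma~\ref{LFilt}(iii), $0$ is essential.

\begin{Lemma}\label{LShift}
Let $X\in K^b(\cW(-k,k))$ be invertible and let $r$ be essential. There is a unique integer $n_r(X)$ such that, for some $\eps$,
$$
X\otimes U_r\cong\Pi^\eps U_r'[n_r(X)]\qquad\text{in }K^b(\bW(-k,k+2r)).
$$
Moreover, ${}^\sigma X$ is invertible and $n_r({}^\sigma X)=n_r(X)$.
\end{Lemma}
\begin{proof}
Let $m=k+2r$. Tensoring on the left with a term of $X$, or of its inverse, preserves $\cJ_{m+2}$. So $X$ induces an equivalence $K^b(\bW(k,m))\to K^b(\bW(-k,m))$ commuting with $\Pi$. Let $Z$ be a minimal complex over $\bW(-k,m)$ representing $X\otimes U_r$. It is indecomposable, and
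$$
\Hom(Z,\Pi^\eps Z[j])\cong\Hom(U_r,\Pi^\eps U_r[j])=0\qquad(j\neq0).
$$
By \eqref{EQuot} and Lemma~\ref{LMin}(ii), $Z$ has only one non-zero term, which must be $U_r'$ or $\Pi U_r'$.

For the last statement, $\sigma$ preserves the categories $\cW$ and $\cJ_{m+2}$. By \eqref{EDiv} and \eqref{ESigma}, it fixes the indecomposable objects $U_r$ and $U_r'$ up to parity shift. It remains to apply $\sigma$ to the isomorphism just obtained.
\end{proof}

\begin{Theorem}\label{TRigid}
Let $X,X'\in K^b(\cW(-k,k))$ be invertible, with $n_r(X)=n_r(X')$ for all essential $r$. Then $X'\simeq X$ or $X'\simeq\Pi X$.
\end{Theorem}
\begin{proof}
Let $Y,Y'$ be the inverses of $X,X'$. Put $P:=Y\otimes X'$ and $P^{-1}:=Y'\otimes X$. By hypothesis, for each $r\geq0$ there is $\eps$ with
\begin{equation}\label{ELayer}
P^{\pm1}\otimes U_r\cong\Pi^\eps U_r\qquad\text{in }K^b(\bW(k,k+2r)).
\end{equation}
(If $r$ is not essential, both sides are zero by \eqref{EQuot}.)

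We prove by downward induction on $r$ that $P\otimes U_r$ and $P^{-1}\otimes U_r$ are stalks in $K^b(\cW(k,m))$, where $m=k+2r$. For large $r$ we have $U_r=0$. Assume the claim for $r+1$. By Lemma~\ref{LFilt}(ii), every $V\in\cW(k,m)\cap\cJ_{m+2}$ lies in $\add(U_{r+1}\otimes V')$ for some $V'$. Hence
\begin{equation}\label{EStalk}
P^{\pm1}\otimes V\ \text{is a stalk for all }V\in\cW(k,m)\cap\cJ_{m+2}.
\end{equation}

Let $Z$ be a minimal complex over $\cW(k,m)$ representing $P\otimes U_r$. We may assume $Z\neq0$. Its image over $\bW(k,m)$ is minimal, so \eqref{ELayer} shows that $Z^j\in\cJ_{m+2}$ for all $j\neq0$. Let $Z^a$ and $Z^b$ be its extreme non-zero terms, with $a\leq b$. If $b>0$, then \eqref{EStalk} gives
$$
\Hom_{K^b}(Z^b[-b],Z)\cong\Hom_{K^b}((P^{-1}\otimes Z^b)[-b],U_r)=0,
$$
which contradicts Lemma~\ref{LMin}(i). If $a<0$, we get a contradiction in the same way from
$$
\Hom_{K^b}(Z,Z^a[-a])\cong\Hom_{K^b}(U_r,(P^{-1}\otimes Z^a)[-a])=0.
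$$
So $P\otimes U_r$ is a stalk. The same argument applies to $P^{-1}$, and the induction is complete.

Since $U_0=1_k$, the complex $P$ is homotopy equivalent to a single bisupermodule. This bisupermodule is indecomposable, because $1_k$ is indecomposable and $P\otimes-$ is an equivalence. Its image in $\bW(k,k)$ is $\Pi^\eps1_k$ by \eqref{ELayer}, and this image is non-zero by Lemma~\ref{LFilt}(iii). Therefore $P\simeq\Pi^\eps1_k$ and $X'\simeq X\otimes P\simeq\Pi^\eps X$.
\end{proof}

\subsection{Descent to the prime field}

\begin{Theorem}\label{TDescent}
If $\theta,\theta'\in\Xi$ and $d(\theta)=d(\theta')$, then $A_\theta\sspl A_{\theta'}$ over $\Fp$.
\end{Theorem}
\begin{proof}
By \S\ref{SSNot}, the weights $\La_0-\theta$ with $\theta\in\Xi$ and $d(\theta)$ fixed form one $W$-orbit. As $\sspl$ is symmetric and transitive, we may assume that $\La_0-\theta$ and $\La_0-\theta'$ differ by a simple reflection, and that $\theta=\theta_k$ and $\theta'=\theta_{-k}$ in the notation of \S\ref{SSCat}. Let $X$ be the invertible complex from Lemma~\ref{LExists} and let $Y$ be its inverse. We take both to be minimal. By Lemma~\ref{LShift} and Theorem~\ref{TRigid}, ${}^\sigma X\cong\Pi^\eps X$ for some $\eps$.

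Let $\mathcal G$ and $\mathcal G'$ be the Grothendieck groups of the abelian categories of supermodules over $A_\theta^\F$ and $A_{\theta'}^\F$, with even homomorphisms. The complex $X$ induces an isomorphism $[X]:\mathcal G\to\mathcal G'$. By Corollary~\ref{CSplit}, $\sigma$ acts trivially on both groups, so $[{}^\sigma X]=[X]$. Hence $\Pi^\eps$ acts trivially on $\mathcal G'$. By the same corollary $\Pi$ does not, and so $\eps=\0$. Thus ${}^\sigma X\cong X$ as complexes, and by uniqueness of inverses ${}^\sigma Y\cong Y$.

An isomorphism ${}^\sigma X\cong X$ is a bijective $\sigma$-semilinear map $\Phi:X\to X$ which preserves degree and parity, and commutes with the differential and with the actions of $A_{\theta'}$ and $A_\theta$. By Lang's theorem for general linear groups, the fixed points of $\Phi$ are an $\Fp$-form of the vector space $X$. They therefore form a complex $X_\circ$ of $(A_{\theta'},A_\theta)$-bisupermodules with $X_\circ^\F\cong X$. In the same way we get $Y_\circ$ with $Y_\circ^\F\cong Y$.

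The terms of $X$ and $Y$ are splendid. By the Noether--Deuring theorem, applied to restrictions to Sylow $p$-subgroups, so are the terms of $X_\circ$ and $Y_\circ$. The homotopy equivalence $Y\otimes X\simeq A_\theta^\F$ is defined over some finite field $\F_{p^s}$. Restricting scalars gives $(Y_\circ\otimes_{A_{\theta'}}X_\circ)^{\oplus s}\simeq A_\theta^{\oplus s}$, and so $Y_\circ\otimes_{A_{\theta'}}X_\circ\simeq A_\theta$ by Krull--Schmidt. Likewise $X_\circ\otimes_{A_\theta}Y_\circ\simeq A_{\theta'}$.
\end{proof}

\section{Brou\'e's conjecture for double covers}

\subsection{Kessar--Schaps equivalences}\label{SSKS}

\begin{proof}[Proof of Theorem D]
Let $\theta=\cont(\rho)+d\de$ and $\theta'=\cont(\rho')+d\de$. By Theorem~\ref{TDescent} and Lemma~\ref{LSuper}(i),(ii),
$$
\cT_{\theta'}\sspl A_{\theta'}\otimes C_{\theta'}^\sop\sspl A_\theta\otimes C_{\theta'}^\sop=\cT_\theta\otimes(C_\theta\otimes C_{\theta'}^\sop).
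$$
The class of $C_\theta\otimes C_{\theta'}^\sop$ is $\ga(\theta')-\ga(\theta)$, which equals $\be(\rho')-\be(\rho)$ by Lemma~\ref{LContent}. By Lemma~\ref{LSuper}(ii), we can replace this factor by $C$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Assume (i). Then $\be(\rho')-\be(\rho)=(\0,a)$, where $a\in\Fp^\times$ is a square in $\kk$. So the superalgebra $C$ of Theorem D has class zero over the finite subfield $\Fp(\sqrt a)$ of $\kk$. By Lemma~\ref{LSuper}(i),(ii), $\Blo_\kk^{\rho,d}\sspl\Blo_\kk^{\rho',d}$. Now Lemmas~\ref{LSuper}(iii) and \ref{LLift} give (ii). Reduction modulo the maximal ideal shows that (ii) implies (iii).

Assume (iii). Derived equivalences extend to $\bar\kk$ and preserve the number of simple modules. Corollary~\ref{CCount} over $\bar\kk$ shows that $\mu(d)=\mu(d')$ and $N(\rho)+d\equiv N(\rho')+d'\pmod2$. The function $\mu$ is strictly increasing on positive integers, so $d=d'$ and $N(\rho)+N(\rho')$ is even. Write $\be(\rho)+d\ga(\de)=(\eps,a)$ and $\be(\rho')+d\ga(\de)=(\eps,a')$. By Corollary~\ref{CCount} over $\kk$, $a$ is a square in $\kk$ if and only if $a'$ is. As $\Fp^\times$ has only two square classes, $aa'$ is a square in $\kk$. By \eqref{EBW}, $aa'$ and $\De(\rho)\De(\rho')$ agree modulo squares, and (i) follows.
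\end{proof}

\begin{proof}[Proof of Theorem C]
By \eqref{EBW}, $\be(\rho)+(\1,-1)=(N(\rho'),(-1)^{N(\rho')}\De(\rho))$. By hypothesis this class equals $\be(\rho')$ over a finite subfield of $\kk$. So Theorem D and Lemma~\ref{LSuper}(i),(ii) give $\Blo_\kk^{\rho,d}\otimes\cC(-1)\sspl\Blo_\kk^{\rho',d}$. Now apply Lemmas~\ref{LSuper}(iii) and \ref{LLift}.
\end{proof}

\begin{Example}\label{ExCounter}
Let $p=5$ and $d=1$, so that $\mu(d)=2$. The cores $(2)$ and $(4)$ both have $N$ odd. Their blocks contain the characters labeled by $(7)$ and $(9)$. We have $\be((7))=(\0,-7)$ and $\be((9))=(\0,9)$, and $-7$ is not a square modulo $5$. By Lemma~\ref{LContent} and Corollary~\ref{CCount}, the block of $\F_5\tA_7$ has two simple modules, while the block of $\F_5\tA_9$ has four.

In general, for any odd $p$ and $d>0$, Lemma~\ref{LRouquier} provides cores $\rho,\rho'$ with $N(\rho)\equiv N(\rho')$ of prescribed parity and $\De(\rho)\De(\rho')$ a non-square modulo $p$. If $N(\rho)+d$ is odd, then $\Blo_\Fp^{\rho,d}$ and $\Blo_\Fp^{\rho',d}$ have different numbers of simple modules. If it is even, their even parts do. So \cite[Conjecture 1.12]{DH} fails for both families of groups.
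\end{Example}

\begin{Remark}
Theorem B classifies the \emph{pairs} formed by a spin block of $\tS_n$ and the block of $\tA_n$ which it covers. We do not claim that one of the two equivalences in (ii) alone always implies (i).
\end{Remark}

\subsection{Brauer correspondents and the main theorem}\label{SSBroue}

\begin{Lemma}\label{LBrauer}
If $d>0$ and $\be(\rho)=\be(\rho')$ in $\BW(\Fp)$, then $\blo_\cO^{\rho,d}\spl\blo_\cO^{\rho',d}$ and $(\blo_\cO^{\rho,d})_\0\spl(\blo_\cO^{\rho',d})_\0$.
\end{Lemma}
\begin{proof}
The superalgebras $\Blo_\Fp^{\rho,0}$ and $\Blo_\Fp^{\rho',0}$ are indecomposable sums of blocks of defect zero, so they are simple. By Proposition~\ref{PSimple} and Lemma~\ref{LContent}, they are central simple of the same class. So there is an invertible $(\Blo_\Fp^{\rho',0},\Blo_\Fp^{\rho,0})$-bisupermodule $V$. Put $B=\Fp N_{\tS_{dp}}(D_d)e_z$. By \eqref{EBrauer}, $V\boxtimes B$ is an invertible $(\blo_\Fp^{\rho',d},\blo_\Fp^{\rho,d})$-bisupermodule. In particular it is projective on each side.

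A Sylow $p$-subgroup of the product of the two normalizers has the form $(P'\times P)\times(D_d\times D_d)$, with $P\leq\tS_{|\rho|}$ and $P'\leq\tS_{|\rho'|}$. Elements of $p$-power order are even, so over this subgroup $V\boxtimes B$ is an ordinary outer tensor product. Its first factor is projective over $P'\times P$, since it belongs to blocks of defect zero. Its second factor is a direct summand of a permutation module. So $V\boxtimes B$ is splendid, and likewise its inverse. The Frattini argument shows that $N_{\tS_{dp}}(D_d)$ contains odd elements. Lemmas~\ref{LSuper} and \ref{LLift} now complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
The case $p=2$ and the case of non-spin blocks were recalled in \S\ref{SSHistory}. A block of defect zero is its own Brauer correspondent. It remains to consider $\Blo_\cO^{\rho,d}$ and $(\Blo_\cO^{\rho,d})_\0$ for $p$ odd and $0<d<p$.

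By Lemma~\ref{LRouquier}, there is a $d$-Rouquier $\bar p$-core $\rho'$ with $\be(\rho')=\be(\rho)$. We apply in turn Theorem B, the theorem of Du and Huang with scalars extended from $\Z_p$ to $\cO$, and Lemma~\ref{LBrauer}. This gives
\begin{gather*}
\Blo_\cO^{\rho,d}\spl\Blo_\cO^{\rho',d}\spl\blo_\cO^{\rho',d}\spl\blo_\cO^{\rho,d},\\
(\Blo_\cO^{\rho,d})_\0\spl(\Blo_\cO^{\rho',d})_\0\spl(\blo_\cO^{\rho',d})_\0\spl(\blo_\cO^{\rho,d})_\0,
\end{gather*}
as required.
\end{proof}

\begin{thebibliography}{KKO}

\bibitem[BM]{BM} J.~V. Breland and S.~K. Miller, \emph{Brauer pairs for splendid Rickard equivalences}, arXiv:2312.10258.

\bibitem[BN]{BN} O. Brunat and R. Nath, \emph{Galois automorphisms and Littlewood decompositions}, arXiv:2509.13264.

\bibitem[BK]{BK} J. Brundan and A. Kleshchev, \emph{Odd Grassmannian bimodules and derived equivalences for spin symmetric groups}, arXiv:2203.14149.

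\bibitem[BS]{BS} J. Brundan and A. Savage, \emph{Isomeric Heisenberg and Kac--Moody categorification I}, arXiv:2511.18587.

\bibitem[CR1]{CR} J. Chuang and R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. \textbf{167} (2008), 245--298.

\bibitem[CR2]{CR2} J. Chuang and R. Rouquier, \emph{Perverse equivalences}, preprint.

\bibitem[DH]{DH} Y. Du and X. Huang, \emph{The refined Brou\'e conjecture for RoCK blocks of double covers of symmetric and alternating groups}, arXiv:2510.02147.

\bibitem[ELV]{ELV} M. Ebert, A.~D. Lauda and L. Vera, \emph{Derived superequivalences for spin symmetric groups and odd $\mathfrak{sl}_2$-categorifications}, arXiv:2203.14153.

\bibitem[EKL]{EKL} A.~P. Ellis, M. Khovanov and A.~D. Lauda, \emph{The odd nilHecke algebra and its diagrammatics}, Int. Math. Res. Not. (2014), 991--1062.

\bibitem[HH]{HH} P.~N. Hoffman and J.~F. Humphreys, \emph{Projective Representations of the Symmetric Groups}, Oxford University Press, 1992.

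\bibitem[Hu]{Hu} X. Huang, \emph{Descent of splendid Rickard equivalences in alternating groups}, arXiv:2111.10922.

\bibitem[KKO]{KKO} S.-J. Kang, M. Kashiwara and S.-j. Oh, \emph{Supercategorification of quantum Kac--Moody algebras}, Adv. Math. \textbf{242} (2013), 116--162.

\bibitem[KKT]{KKT} S.-J. Kang, M. Kashiwara and S. Tsuchioka, \emph{Quiver Hecke superalgebras}, J. Reine Angew. Math. \textbf{711} (2016), 1--54.

\bibitem[KeL]{KeL} R. Kessar and M. Linckelmann, \emph{Descent of equivalences and character bijections}, arXiv:1705.07227.

\bibitem[KS]{KS} R. Kessar and M. Schaps, \emph{Crossover Morita equivalences for blocks of the covering groups of the symmetric and alternating groups}, J. Group Theory \textbf{9} (2006), 715--730.

\bibitem[KhL]{KhL} M. Khovanov and A.~D. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory \textbf{13} (2009), 309--347.

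\bibitem[K]{K} A. Kleshchev, \emph{RoCK blocks of double covers of symmetric groups and generalized Schur algebras}, arXiv:2411.03653.

\bibitem[KL1]{KL1} A. Kleshchev and M. Livesey, \emph{RoCK blocks for double covers of symmetric groups and quiver Hecke superalgebras}, arXiv:2201.06870.

\bibitem[KL2]{KL2} A. Kleshchev and M. Livesey, \emph{RoCK blocks for double covers of symmetric groups over a complete discrete valuation ring}, arXiv:2309.14489.

\bibitem[La]{Lam} T.~Y. Lam, \emph{Introduction to Quadratic Forms over Fields}, American Mathematical Society, 2005.

\bibitem[LS]{LS} R. Leabovich and M. Schaps, \emph{Crossover Morita equivalences of spin representations of the symmetric and alternating groups}, arXiv:0910.5070.

\bibitem[Ri]{Ri} J. Rickard, \emph{Splendid equivalences: derived categories and permutation modules}, Proc. London Math. Soc. \textbf{72} (1996), 331--358.

\bibitem[Ro]{Ro} R. Rouquier, \emph{$2$-Kac--Moody algebras}, arXiv:0812.5023.

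\bibitem[Tu]{Tu} A. Turull, \emph{The Schur index of projective characters of symmetric and alternating groups}, Ann. of Math. \textbf{135} (1992), 91--124.

\bibitem[Wa]{Wa} C.~T.~C. Wall, \emph{Graded Brauer groups}, J. Reine Angew. Math. \textbf{213} (1964), 187--199.

\end{thebibliography}

\end{document}
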